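# The cohomological Hall algebra of a K3 surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the cohomological Hall algebra of all coherent sheaves on a projective K3 surface. We also compute that of the semistable objects of any phase, for any polarisation or any Bridgeland stability condition in the distinguished component. Each algebra is the enveloping algebra (completed, in the first case) of a sum of root spaces of one explicit Lie algebra, which depends only on the Mukai lattice. The isomorphism sends explicit vertex operators to the reduced virtual classes of the moduli stacks. No primitivity or genericity is assumed. As consequences we obtain (1) tautological generation for all Mukai vectors, with all relations, (2) generation by classes of rank zero and classes of line bundles, and (3) an explicit model for the BPS algebra and for the intersection cohomology of singular moduli spaces.

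## 1. Introduction

The subject of this paper is the Borel–Moore homology of the stack of coherent sheaves on a complex projective K3 surface $S$. With the product defined by Kapranov and Vasserot [KV23], it is the cohomological Hall algebra (CoHA) of $S$. There are also CoHAs of semistable sheaves and of Bridgeland semistable objects. These are a mathematical form of the algebras of BPS states of Harvey and Moore [HM98], who predicted from string duality that for a K3 surface they are governed by vertex operators on the Mukai lattice.

Davison, Hennecart and Schlegel Mejia [DHS23] determined a subalgebra of the CoHA of semistable sheaves, the BPS algebra. It is the enveloping algebra of half of a generalised Kac–Moody algebra, generated by intersection cohomology. Their theorem leaves three things open:

- the size of the spaces of generators;
- the product on the rest of the CoHA, which their PBW theorem describes only as a vector space;
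- the products between sheaves of different slopes.

We settle all three.

### 1.1. An affinised Lie algebra of physical states

Let $\Lambda=H^*(S,\mathbb Z)$ carry the negative of the Mukai pairing, so that $(v(E),v(F))=\chi(E,F)$. Put $n(v)=1-\frac12(v,v)$. Let $V$ be the lattice vertex algebra of $\Lambda$. Let $B=\mathbb Q[x_0,x_1,\dots,\beta_{-1},\beta_{-2},\dots]$ be the $\beta\gamma$-system, with fields
$$x(z)=\sum_k x_kz^k,\qquad \beta(z)=\sum_k\beta_kz^{-k-1},\qquad [\beta_k,x_l]=\delta_{kl},$$
and conformal vector $\beta_{-1}x_1$. Then $W=V\otimes B$ has central charge $26$.

For a Virasoro module $M$, let $P(M)$ be the space of vectors of weight one killed by all $L_m$ with $m>0$, and let $\mathrm{Sp}(M)=\sum_{m<0}L_mM$. Define
$$\hat{\mathfrak g}=P(W)/\big(P(W)\cap \mathrm{Sp}(W)\big)=\bigoplus_{v\in\Lambda}\hat{\mathfrak g}_v,\qquad [a,b]=a_{(0)}b .$$
For $v\ne0$, let $\mathfrak g_v\subset\hat{\mathfrak g}_v$ be the part not involving $x_0$. This is the usual space of physical states of momentum $v$ of the bosonic string. It contains
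$$J_v=\tfrac1{n!}\,\beta_{-1}^{\,n}\,e^v,\qquad n=n(v).$$
We set $J_v=0$ if $n(v)<0$. The cohomological degree on $\hat{\mathfrak g}$ gives $x_k$, $\beta_{-k}$ and $V$ the degrees $2$, $-2$ and $0$.

The *tautological ring* $R$ is the polynomial ring on symbols $p_k(\gamma)$ of degree $2k$, for $k\geq1$, linear in $\gamma\in\Lambda_{\mathbb Q}$. It acts on $\hat{\mathfrak g}$ by $p_k(\gamma)=\operatorname{ad}(x_0^k\gamma_{-1})$. We will see that $\hat{\mathfrak g}_v=R\,J_v$ for $v\neq0$.

### 1.2. The CoHA as an enveloping algebra

Fix an ample class $H$, and let $P_v$ be the Hilbert polynomial of $v\in\Lambda_{\rm alg}$. We consider the following categories $\mathcal A$, each with a set of classes $\Gamma_{\mathcal A}\subset\Lambda_{\rm alg}$.

- **(a)** $\mathcal A=\mathcal P(\phi)$, for a stability condition $\sigma=(Z,\mathcal P)$ in the component $\mathrm{Stab}^\dagger(S)$ of [Bri08]. Here $\Gamma_{\mathcal A}=\{v: Z(v)\in\mathbb R_{>0}e^{i\pi\phi}\}$.
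- **(b)** $\mathcal A=\mathrm{Coh}^\rho$, the Gieseker semistable sheaves with reduced Hilbert polynomial $\rho$. Here $\Gamma_{\mathcal A}=\{v:P_v\in\mathbb Q_{>0}\,\rho\}$.
- **(c)** $\mathcal A=\mathrm{Coh}$, all coherent sheaves. Here $\Gamma_{\mathcal A}=\{v:P_v(m)>0\text{ for }m\gg0\}$.

Put $\hat{\mathfrak g}_{\mathcal A}=\bigoplus_{v\in\Gamma_{\mathcal A}}\hat{\mathfrak g}_v$, and define $\mathfrak g_{\mathcal A}$ likewise. Let $\mathcal H_{\mathcal A}=\bigoplus_vH^{\rm BM}(\mathfrak M_{\mathcal A,v})$ be the CoHA, with the usual sign twist (§3.1). The ring $R$ acts on it through the Chern character of the universal object. Each stack has a reduced virtual class $[\mathfrak M_{\mathcal A,v}]^{\rm red}$.

**Theorem 1.1.** *Let $\mathcal A$ be of type (a) or (b). There is a unique isomorphism of graded algebras $\Phi\colon \mathbf U(\hat{\mathfrak g}_{\mathcal A})\to\mathcal H_{\mathcal A}$ such that*
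$$\Phi(\tau J_v)=\tau\cap[\mathfrak M_{\mathcal A,v}]^{\rm red}\qquad(\tau\in R,\ v\in\Gamma_{\mathcal A}).\tag{1.1}$$

A *type* is a sequence $\alpha=(v_1,\dots,v_l)$ in $\Gamma_{\rm Coh}$ whose reduced Hilbert polynomials satisfy $\rho_1>\dots>\rho_l$. Polynomials of lower degree count as larger. Put
$$\mathbf U_\alpha=\mathbf U(\hat{\mathfrak g}_{\mathrm{Coh}^{\rho_1}})_{v_1}\cdots\mathbf U(\hat{\mathfrak g}_{\mathrm{Coh}^{\rho_l}})_{v_l}.$$
By the PBW theorem, $\mathbf U(\hat{\mathfrak g}_{\rm Coh})_v=\bigoplus_\alpha\mathbf U_\alpha$, where $\alpha$ runs over the types with sum $v$.

**Theorem 1.2.** *Formula (1.1) defines an injective algebra homomorphism $\Phi\colon\mathbf U(\hat{\mathfrak g}_{\rm Coh})\to\mathcal H_{\rm Coh}$. In each degree $v$ it extends to an isomorphism of topological vector spaces*
$$\prod_\alpha\mathbf U_\alpha\xrightarrow{\ \cong\ }H^{\rm BM}(\mathfrak M_{{\rm Coh},v}).$$
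*Thus the CoHA of $S$ is the completed enveloping algebra of $\hat{\mathfrak g}_{\rm Coh}$.*

### 1.3. Tautological generation and the BPS algebra

**Corollary 1.3.**

1. *In all three cases, the classes $\tau\cap[\mathfrak M_{\mathcal A,v}]^{\rm red}$ span a Lie algebra and generate $\mathcal H_{\mathcal A}$ (topologically, in case (c)). For $v\in\Gamma_{\mathcal A}$, those of degree $v$ span a copy of $H^*(S^{[n(v)]})\otimes\mathbb Q[u]$, read as zero if $n(v)<0$. Their linear relations and commutators depend neither on $\mathcal A$ nor on the complex structure of $S$.*
2. *The algebra $\mathcal H_{\rm Coh}$ is topologically generated by these classes with $v$ of rank zero, together with the classes $[\mathfrak M_{{\rm Coh},v}]^{\rm red}$ with $v$ the Mukai vector of a line bundle.*

**Corollary 1.4.** *For $\mathcal A=\mathrm{Coh}^\rho$, the BPS algebra of [DHS23] is the subalgebra $\Phi(\mathbf U(\mathfrak g_{\mathcal A}))$. If $v$ is a primitive positive root in the sense of that paper, then*
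$$\mathrm{IH}^*(M_H(v))\cong\big(\mathfrak g_{\mathcal A}/[\mathfrak g_{\mathcal A},\mathfrak g_{\mathcal A}]\big)_v .$$

Here $v$ may be divisible and $H$ may lie on a wall.

### 1.4. Comparison with earlier work

The closest results are those of Davison, Hennecart, Kinjo, Schiffmann and Vasserot [DHKSV26]. They construct a coproduct in cases (b) and (c), and deduce that the CoHA is a (completed) enveloping algebra of its primitive elements. For one-dimensional sheaves they prove $\chi$-independence, which we use, and they identify the primitive elements with the tautological multiples of the reduced class. See [DH26] for tautological generation for preprojective algebras. The new content of Theorems 1.1 and 1.2 is the determination of the Lie algebra, with its bracket, in all ranks.

The CoHA of zero-dimensional sheaves was computed by Mellit, Minets, Schiffmann and Vasserot [MMSV23]. We follow their plan of combining a faithful Hecke action with a dimension count. Vertex operators act on Hilbert schemes in the work of Nakajima and Grojnowski, of Carlsson–Okounkov [CO12], and, for K3 surfaces, of DeHority [DeH20]. Our Proposition 4.3 is in the spirit of [CO12].

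We take from Joyce [Joy21] the interpretation of $V$ as the dual of $R$, and of its bracket as a pushforward along a projective bundle; see also [BLM24]. Proposition 2.4 adapts the light-cone gauge and the argument of Goddard and Thorn [GT72]. Lemma 6.1 uses the familiar vanishing of virtual classes that have a second trivial obstruction.

The central observation of the proof is that the stack of triangles $K\to F\to E$ has a single reduced virtual class, which can be computed from either pair $(K,E)$ or $(K,F)$. The first pair gives the Hall product and the second gives a vertex operator. A cyclic symmetry in $\hat{\mathfrak g}$ compares the two.

### 1.5. Notations and conventions

- Homology and cohomology have rational coefficients.
- We fix a bimultiplicative sign $\varepsilon\colon\Lambda\times\Lambda\to\{\pm1\}$ with $\varepsilon(v,w)\varepsilon(w,v)=(-1)^{(v,w)}$. It is both the cocycle of $V$ and the twist of the CoHA.
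- Stacks are derived, with virtual classes and pullbacks as in [Kha19].
- In a Hall product the subobject is written first.
- $\operatorname{Res}_z$ denotes the coefficient of $z^{-1}$.

## 2. Vertex algebras and physical states

### 2.1. The tautological ring and the lattice vertex algebra

Let $\Delta$ be the coproduct on $R$ for which the $p_k(\gamma)$ are primitive. For $v\in\Lambda$, write $R_v$ for $R$ equipped with the derivation
$$\partial p_k(\gamma)=k\,p_{k-1}(\gamma),\qquad p_0(\gamma)=(\gamma,v).$$
An *$(R_v,\partial)$-module* is an $R$-module $M$ with a locally nilpotent operator $\partial$ obeying the Leibniz rule. We write $M^\partial$ for the kernel of $\partial$. If $v\neq0$, choose $u=p_1(\gamma)$ with $(\gamma,v)=1$. Then $[\partial,u]=1$, so
$$M=M^\partial\otimes\mathbb Q[u],\quad\text{and }\partial\text{ is surjective on }M.\tag{2.1}$$

The Fock space $V_v$ is generated from $e^v$ by modes $\gamma_k$ with $[\gamma_k,\gamma'_{-l}]=k(\gamma,\gamma')\delta_{kl}$. For $\tau\in R$ and $a\in V_v$, apply $\tau$ to $a$ with $p_k(\gamma)$ acting as $\gamma_k$, and let $\langle\tau,a\rangle$ be the coefficient of $e^v$. This identifies $V_v$ with the graded dual of $R$, and $L_{-1}$ with the transpose of $\partial$.

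Write $\log(1+s-t)=\sum c_{ij}s^it^j$, and let $\gamma^{(\nu)},\bar\gamma^{(\nu)}$ be dual bases of $\Lambda_{\mathbb Q}$. Wick's theorem gives, for $a\in V_v$ and $b\in V_w$,
$$\langle1,Y(a,z)b\rangle=\varepsilon(v,w)\,\langle\Omega(z),a\otimes b\rangle,\tag{2.2}$$
where
$$\Omega(z)=z^{(v,w)}\exp\Big(\sum_{i+j>0}\sum_\nu c_{ij}\,z^{-i-j}\,p_i(\gamma^{(\nu)})\otimes p_j(\bar\gamma^{(\nu)})\Big).$$

### 2.2. The Lie algebra of modes

Regard $\mathbb Q[x]$ as a commutative vertex algebra with derivation $\partial=d/dx$. The zeroth product of $V[x]$ makes
$$\mathfrak L=V[x]/(L_{-1}+\partial)V[x]$$
a Lie algebra, with $[a(x),b(x)]=\operatorname{Res}_zY(a(x+z),z)b(x)$. It acts $\mathbb Q[x]$-linearly on $V[x]$. Setting $x=0$ gives the action on $V$ in which $ax^k$ acts as $a_{(k)}$.

With $p_k(\gamma)=\operatorname{ad}(\gamma_{-1}x^k)$, each $\mathfrak L_v$ is an $(R_v,\partial)$-module. For $\xi=\sum\xi'\otimes\xi''\in R\otimes R$, put
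$$[X,Y]_\xi=\sum[\xi'X,\xi''Y].$$
Then $\tau[X,Y]_\xi=[X,Y]_{\Delta(\tau)\xi}$.

**Lemma 2.1.** *Let $v$, $w$ and $v+w$ be nonzero.*

1. *The space $\mathfrak L_v^\partial=V_v/L_{-1}V_v$ is the graded dual of $R_v^\partial$. Writing $\int X=\langle1,X\rangle$, an element $X\in\mathfrak L_v^\partial$ is determined by the numbers $\int\tau X$ with $\tau\in R_v^\partial$.*
2. *Every nonzero $(R_v,\partial)$-submodule of $\mathfrak L_v$ contains $e^v$.*
3. *For $\xi\in(R_v\otimes R_w)^\partial$, $a\in V_v$ and $b\in V_w$,*
$$\int[a,b]_\xi=\varepsilon(v,w)\operatorname{Res}_z\big\langle(e^{z\partial}\otimes1)(\xi)\,\Omega(z),\,a\otimes b\big\rangle .$$

*Proof.* The action of $\tau$ lifts to $V_v[x]$, where it is $e^{x\partial}\tau$ evaluated on the modes $\gamma_k$. The operator $L_{-1}+\partial$ is an endomorphism of this $(R_v,\partial)$-module, and $V_v[x]^\partial=V_v$. So (1) follows from (2.1).

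A nonzero submodule contains a nonzero $X$ with $\partial X=0$. Choose $\tau\in R_v^\partial$ homogeneous of maximal degree with $\int\tau X=1$. Then $\tau X=e^v$, which proves (2).

Part (3) follows from (2.2), since $(e^{(x+z)\partial}\otimes e^{x\partial})\xi=(e^{z\partial}\otimes1)\xi$. ∎

**Proposition 2.2.** *Let $h,f_0\in\Lambda$ with $h\neq0$, and put $\mathfrak a=\bigoplus_{(h,v)<0}\mathfrak L_v$. Let $y\in\mathbf U(\mathfrak a)$ be nonzero and $\Lambda$-homogeneous. For $f=f_0+mh$ with $m\gg0$, the adjoint action of $y$ is nonzero on $\mathbb Q[x]e^f\subset\mathfrak L_f$.*

*Proof.* *Step 1: $\mathbf U(\mathfrak a)$ acts faithfully on $V$.* For $X\in\mathfrak L$ put $X^t=e^{t\partial}X$. The commutator formula reads
$$X\,Y(a,t)b=Y(X^ta,t)b+Y(a,t)Xb.\tag{2.3}$$

We first check the standard fact that $Y\colon(V\otimes V)[t^{\pm1}]\to V((t))$ is injective. Apply (2.3) to $X=\gamma_{-1}\varphi$ with $\varphi\in\mathbb Q[t^{\pm1}][x]$. Finite jets of $\varphi$ at $x=0$ and $x=t$ can be prescribed independently. So the kernel of $Y$ is stable under $\gamma_k\otimes1$ and $1\otimes\gamma_k$ for all $k\geq0$. If it were nonzero, it would contain a nonzero multiple of some $e^g\otimes e^{g'}$, which is impossible.

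Let $I\subset\mathbf U(\mathfrak a)$ be the annihilator of $V$. By (2.3) and injectivity, followed by setting $t=0$, the ideal $I$ annihilates $V\otimes V$. So $I$ is a graded coideal. A nonzero coideal of $\mathbf U(\mathfrak a)$ meets $\mathfrak a$ nontrivially, so it suffices to show that $I\cap\mathfrak L_v=0$ when $(h,v)<0$. This intersection is stable under $R$ and $\partial$. It does not contain $e^v$, because $(e^v)_{(0)}e^h\ne0$. Lemma 2.1(2) now applies.

*Step 2: $y\,e^f\neq0$ in $V$ for $m\gg0$.* Choose $b\in V_g$ with $yb\ne0$. The element $y$ is a polynomial in finitely many modes, of degrees $v_i$ say. There is an $N$ such that $y$ commutes with $Y(e^c,t)$ whenever $(c,v_i)\geq N$ for all $i$. Call such $c$ *large*.

If $c_1,\dots,c_l$ have sum $g-f$, then $Y(e^{c_1},t_1)\cdots Y(e^{c_l},t_l)e^f$ is an invertible scalar series times
$$\exp\Big(\sum_j\sum_{k>0}(c_j)_{-k}\,t_j^k/k\Big)e^g .$$
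Let $c_1,\dots,c_{l-1}$ consist of sufficiently many copies of a basis of $\Lambda_{\mathbb Q}$ made of large classes. Then $b$ lies in the span of the coefficients of this series. The remaining class $c_l=g-f-\sum_{j<l}c_j$ is large for $m\gg0$. So $ye^f=0$ would force $yb=0$.

*Step 3: passage to $\mathfrak L$.* By Step 2, the element $ye^f\in V_{g'}[x]$ is nonzero, and its degree $g'$ is nonzero for $m\gg0$. Put $d=L_{-1}+\partial$. It suffices to show that the largest $\mathbb Q[x]$-submodule $M$ of $dV_{g'}[x]$ is zero.

If $da\in M$, the identity $x^{j+1}da=d(x^{j+1}a)-(j+1)x^ja$ shows that $a\in M$. So $M\subset dM$. But $L_{-1}$ is injective on $V_{g'}$, so $d$ raises the top $L_0$-weight of a vector by one. Weights are bounded below, hence $M=0$. ∎

### 2.3. Physical states

For $a\in P(W)$, the operator $a_{(0)}$ commutes with the Virasoro algebra. This applies to the commuting operators $p_k(\gamma)=(x_0^k\gamma_{-1})_{(0)}$ and to $\partial=\beta_0=\partial/\partial x_0$. They make $W_v$ an $(R_v,\partial)$-module. By (2.1), for $v\ne0$ we have
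$$\hat{\mathfrak g}_v=\mathfrak g_v\otimes\mathbb Q[u],\qquad\mathfrak g_v=\hat{\mathfrak g}_v^\partial=P(W_v^\partial)/\big(P(W_v^\partial)\cap\mathrm{Sp}(W_v^\partial)\big).$$
Here $W_v^\partial$ is a Fock space of $26$ bosons, since $\beta(z)$ and $x'(z)$ span a hyperbolic plane. The following facts are classical. They do not depend on the signature, as they can be checked over $\mathbb C$.

**Theorem 2.3** ([GT72], [Bor90]). *Let $v\neq0$.*

1. *The dimension of $\mathfrak g_v$ is the coefficient of $q^{n(v)}$ in $\prod_{k\geq1}(1-q^k)^{-24}$.*
2. *The scalar $a_{(1)}b$ defines an invariant perfect pairing between $\mathfrak g_v$ and $\mathfrak g_{-v}$, and $[a,b]=(a_{(1)}b)\,v_{-1}$.*

If $n=n(v)\geq0$, the cohomological degrees of $\mathfrak g_v$ lie in $[-2n,2n]$. The two extreme pieces are spanned by $J_v$ and $O_v=x_1^ne^v$, and
$$(O_v)_{(1)}J_{-v}=\varepsilon(v,v).\tag{2.4}$$

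### 2.4. Physical states as modes

**Proposition 2.4.** *There is a Lie algebra homomorphism $\iota\colon\hat{\mathfrak g}\to\mathfrak L$ with the following properties.*

1. *It commutes with $R$ and $\partial$. It preserves degrees if $ax^k$ is given degree $2(k+1-\operatorname{wt}a)$.*
2. *We have $\iota(O_v)=e^v$. If $n(v)=1$, then $\iota(J_v)=-L_{-2}e^v$.*
3. *It commutes with the isomorphisms of Fock spaces induced by any isometry of $\Lambda_{\mathbb Q}$ taking $v\in\Lambda$ to $v'\in\Lambda$.*

*Proof.* *Step 1: construction.* The localisation $W'=W[x_1^{-1}]$ is a vertex algebra, as in [MSV99]; the field $x'(z)^{-1}$ is expanded around $x_1$. It has the vertex subalgebra
$$C=V\otimes\mathbb Q[x_0,x_1^{\pm1},x_2,\dots].$$
On $B$ we have $L_m=\sum_kk:\!x_k\beta_{k+m}\!:$, so $C$ is stable under $L_m$ for $m\geq-1$.

Filter $W'$ by degree in the variables $\beta_{-k}$. For $j\geq2$, the leading term of $L_{-j}$ is multiplication by $\sum_{k=1}^{j-1}kx_k\beta_{k-j}$. Since $x_1$ is invertible, these elements are obtained from the $\beta_{-k}$ by a triangular change of variables. Hence $W'$ is freely generated from $C$ by the enveloping algebra of $\operatorname{span}(L_{-j}:j\ge2)$. Consequently
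$$W'=C\oplus\sum_{j\geq2}L_{-j}W',\qquad W'/\mathrm{Sp}(W')=C/L_{-1}C .$$

The substitution $x_0\mapsto x$, $x_1\mapsto1$, $x_k\mapsto0$ for $k\geq2$ is a vertex algebra homomorphism $C\to V[x]$. It induces a map $W'/\mathrm{Sp}(W')\to\mathfrak L$, and hence the map $\iota$.

*Step 2: each $a\in P(W')$ is congruent modulo $\mathrm{Sp}(W')$ to an element of $C\cap P(W')$.* Write $a=k+s$ with $k\in C$ and $s\in\mathrm{Sp}(W')$ of weight one.

Put $\tilde L=L_2+\frac32L_1^2$, and write $s=L_{-1}s_0+L_{-2}s_1$. Modulo $\mathrm{Sp}(W')$ we have
$$L_1s\equiv0,\qquad \tilde Ls\equiv(3-3)L_1s_0+(\tfrac c2-4-9)s_1=0,$$
because $c=26$. So $L_1k$ and $\tilde Lk$ lie in $C\cap\mathrm{Sp}(W')=L_{-1}C$. Equivalently,
$$L_1k=L_{-1}k_1,\qquad L_2k=3k_1+L_{-1}k_2,$$
for some $k_1,k_2\in C$ of weights $-1,-2$.

Extend $L_{-1},L_0,L_1,L_2$ to $C\oplus\mathbb Q\theta$ by sending $\theta$ to $k,0,k_1,k_2$. The relations
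$$[L_0,L_m]=-mL_m,\qquad[L_1,L_{-1}]=2L_0,\qquad[L_2,L_{-1}]=3L_1$$
still hold.

Let $r$ be a homogeneous Lie polynomial in $L_1,L_2$ that vanishes in the Virasoro algebra. We claim that $r\theta=0$. The displayed relations express $[r,L_{-1}]$ as another such polynomial, of lower degree. By induction,
$$L_{-1}r\theta=rL_{-1}\theta=rk=0.$$
A vector of $W'$ killed by $L_{-1}$ is central, so it has weight zero. Since $r\theta$ has negative weight, it vanishes.

Thus $\operatorname{span}(L_m:m\geq1)$ acts on $C\oplus\mathbb Q\theta$, locally nilpotently. The action integrates to the group $G$ of substitutions $t\mapsto t+O(t^2)$. Writing $\sum_{k\geq0} x_kt^k=x_0+x_1g(t)$ with $g\in G$ identifies $C$ with $V[x_0,x_1^{\pm1}]\otimes\mathbb Q[G]$. This is an injective $G$-module. So there is $k_0\in C$ of weight zero such that $\theta-k_0$ is $G$-invariant. Then
$$k-L_{-1}k_0=L_{-1}(\theta-k_0)$$
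is killed by $L_1$ and $L_2$, and is congruent to $a$.

*Step 3: conclusion.* Let $a,b\in P(W)$, and let $a',b'\in C\cap P(W')$ be congruent to them. Zero modes of elements of $P(W')$ preserve $\mathrm{Sp}(W')$. By skew-symmetry,
$$a_{(0)}b\equiv a_{(0)}b'\equiv-b'_{(0)}a\equiv-b'_{(0)}a'\equiv a'_{(0)}b' .$$
So $\iota$ is a Lie algebra homomorphism. It commutes with $R$ because $\iota(x_0^k\gamma_{-1})=\gamma_{-1}x^k$.

The formula for $\iota(J_v)$ follows from
$$L_{-2}(x_1^{-1}e^v)=x_1^{-1}L^V_{-2}e^v+\beta_{-1}e^v-3x_3x_1^{-2}e^v,$$
where $L^V_{-2}$ is the operator of $V$. The other properties are immediate from the construction. ∎

For $Y\in\mathfrak g_v$ we write $\int Y=\int\iota(Y)$.

### 2.5. Cyclic symmetry

**Lemma 2.5.** *Let $v\ne0$.*

1. *Every $p_k(\gamma)$ annihilates $[\hat{\mathfrak g}_v,\hat{\mathfrak g}_{-v}]$.*
2. *For $Y\in\mathfrak g_v$ we have $[Y,J_{-v}]=\varepsilon(v,v)\,(\int Y)\,v_{-1}$.*

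*Proof.* We have $L_1(\varphi(x_0)\beta_{-1})=\varphi'(x_0)$ and $\varphi(x_0)x_1\in L_{-1}W$. So $\hat{\mathfrak g}_0$ is spanned by $\beta_{-1}$ and the commuting elements $x_0^k\gamma_{-1}$. Since $[\partial,u\otimes1]=1$, the operator $\partial$ is surjective on $\hat{\mathfrak g}_v\otimes\hat{\mathfrak g}_{-v}$. Hence $[\hat{\mathfrak g}_v,\hat{\mathfrak g}_{-v}]$ lies in $\partial\hat{\mathfrak g}_0$, which is the span of the $x_0^k\gamma_{-1}$. This proves (1).

By Theorem 2.3(2), both sides of (2) vanish on homogeneous $Y$ of degree other than $2n(v)$. They agree on $O_v$ by (2.4). ∎

Let $v_1+v_2+v_3=0$, with $v_1,v_2$ linearly independent. Let $R_{123}$ be the quotient of $R_{v_1}\otimes R_{v_2}\otimes R_{v_3}$ by the sums of the three copies of each $p_k(\gamma)$. The product of any two factors maps isomorphically onto $R_{123}$, compatibly with $\partial$. For $\xi\in R_{123}$, write $\xi_{ij}\in R_{v_i}\otimes R_{v_j}$ for its representative.

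**Proposition 2.6.** *For $\xi\in R_{123}^\partial$,*
$$\varepsilon(v_1,v_2)\int[J_{v_1},J_{v_2}]_{\xi_{12}}=\varepsilon(v_2,v_3)\int[J_{v_2},J_{v_3}]_{\xi_{23}} .$$

*Proof.* Apply a lift of $\xi$ to $J_{v_1}\otimes J_{v_2}\otimes J_{v_3}$, and write the Jacobi identity for the result. By Lemma 2.5(1), each of the three terms is independent of the lift. So we may compute them with $\xi_{12}$, $\xi_{23}$ and $\xi_{31}$ respectively.

Put $I_{ij}=\int[J_{v_i},J_{v_j}]_{\xi_{ij}}$. Lemma 2.5(2) gives
$$\varepsilon(v_3,v_3)I_{12}\,v_3+\varepsilon(v_1,v_1)I_{23}\,v_1+\varepsilon(v_2,v_2)I_{31}\,v_2=0 .$$
The only linear relation among the $v_i$ is $v_1+v_2+v_3=0$, so the three coefficients are equal. Finally, $\varepsilon(v_3,v_3)\varepsilon(v_1,v_2)=\varepsilon(v_1,v_1)\varepsilon(v_2,v_3)$ by bimultiplicativity. ∎

## 3. Moduli stacks of objects on a K3 surface

### 3.1. The cohomological Hall algebra

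Let $\mathfrak M_v$ be the derived stack of objects of $D^b(S)$ with Mukai vector $v$ and no negative self-extensions. It is quasi-smooth of virtual dimension $-(v,v)$. The objects of $\mathcal A$ form an open substack $\mathfrak M_{\mathcal A,v}$, and we put
$$\mathcal H^i_{\mathcal A,v}=H^{\rm BM}_{-i-(v,v)}(\mathfrak M_{\mathcal A,v}).$$
In cases (a) and (b) the stack has finite type [Tod08]. In case (c), the group is the inverse limit of the groups of the quasi-compact open substacks, and has the limit topology.

The stack $\mathfrak E$ of short exact sequences gives a correspondence
$$\mathfrak M_{\mathcal A,v}\times\mathfrak M_{\mathcal A,w}\xleftarrow{\ q\ }\mathfrak E\xrightarrow{\ \pi\ }\mathfrak M_{\mathcal A,v+w},$$
with $q$ quasi-smooth and $\pi$ proper. The product is
$$a*b=\varepsilon(v,w)\,\pi_*q^!(a\boxtimes b).$$
It is associative and continuous; see [KV23] and [DPS22].

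### 3.2. Tautological classes

For a family $\mathcal E$ of objects, define classes on the base by
$$\sum_{k\geq0}p_k(\gamma)/k!=\big(\gamma,\ \operatorname{ch}(\mathcal E)\sqrt{\operatorname{td}_S}\big),$$
where the pairing is taken in the Künneth factor $H^*(S)$. The $p_k(\gamma)$ act on $\mathcal H_{\mathcal A}$ by derivations. Tensoring $\mathcal E$ by a line bundle from the base, with first Chern class $\zeta$, replaces $\tau$ by $e^{\zeta\partial}\tau$.

For a perfect complex $\mathcal W$ put $e_z(\mathcal W)=\sum_iz^{\operatorname{rk}\mathcal W-i}c_i(\mathcal W)$. By Grothendieck–Riemann–Roch, the value of $\Omega(z)$ on a pair of families is
$$\Omega(z)(\mathcal E,\mathcal F)=e_z\big(\mathrm{RHom}(\mathcal F,\mathcal E)\big).\tag{3.1}$$

Let $\mathcal W$ be a complex of vector bundles in degrees $0$ and $1$ on a quasi-smooth stack $\mathfrak X$. Let $\mathbb P(\mathcal W)\subset\mathbb P(\mathcal W^0)$ be the derived zero locus of the induced section of $\mathcal W^1(1)$, and put $\zeta=c_1(\mathcal O(1))$. The projective bundle formula says that
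$$\zeta^j\cap[\mathbb P(\mathcal W)]^{\rm vir}\quad\text{pushes forward to}\quad\operatorname{Res}_z\,z^je_z(\mathcal W)^{-1}\cap[\mathfrak X]^{\rm vir}.\tag{3.2}$$

### 3.3. Reduced classes

The derived Picard stack $\mathbf{Pic}$ of $S$ has smooth truncation $\mathrm{Pic}$ and trivial obstruction bundle $H^2(\mathcal O_S)$. In particular $[\mathbf{Pic}]^{\rm vir}=0$.

The derivative of $\det\colon\mathfrak M_v\to\mathbf{Pic}$ is the trace [STV15]. For $E\neq0$, the trace $\mathrm{Ext}^2(E,E)\to H^2(\mathcal O_S)$ is surjective, being dual to $\mathbb C\to\mathrm{End}(E)$. So $\det$ is quasi-smooth for $v\ne0$. We put
$$\mathfrak M_v^{\rm red}=\mathfrak M_v\times_{\mathbf{Pic}}\mathrm{Pic}.$$
This stack is quasi-smooth and has the same truncation as $\mathfrak M_v$. For $\mathfrak U\subset\mathfrak M_v$ open, $[\mathfrak U]^{\rm red}$ denotes the restriction of its virtual class. It has degree $-2n(v)$. On the locus of simple objects, $\mathfrak M_v^{\rm red}$ is smooth.

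## 4. Smooth moduli spaces and Hecke correspondences

### 4.1. Fundamental classes

We use the following known result.

**Theorem 4.1.** *Let $v\in\Lambda_{\rm alg}$ be primitive and $\sigma\in\mathrm{Stab}^\dagger(S)$. Suppose that all $\sigma$-semistable objects of class $v$ are stable. Then $M_\sigma(v)$ is nonempty if and only if $n=n(v)\geq0$. In that case it is smooth and projective. Moreover, there are an isometry of $\Lambda_{\mathbb Q}$ taking $v$ to $(1,0,1-n)$ and a ring isomorphism $H^*(M_\sigma(v))\cong H^*(S^{[n]})$ that preserves integration and matches the $\partial$-invariant tautological classes along this isometry.*

Nonemptiness and projectivity are in [BM14]. The last assertion is Markman's theorem [Mar08], as stated in [Obe22, Theorem 2.4 and Remarks 2.1, 2.2]. For $n=1$ it is Mukai's isometry. It passes from sheaves to Bridgeland stable objects because it is invariant under deformations and twisted Fourier–Mukai equivalences, and these connect $M_\sigma(v)$ to a moduli space of sheaves ([BM14, §7], [Yos06, §3]).

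Call $M$ *regular* if it is such an $M_\sigma(v)$, or a moduli space of torsion-free sheaves of rank one. The corresponding reduced stack $\mathfrak K$ is a $\mathbb G_m$-gerbe over $M$. So $H^{\rm BM}(\mathfrak K)=H_*(M)\otimes\mathbb Q[u]$, and the classes in $R_v^\partial$ descend to $M$. Pairing with them defines a map $H_*(M)\to\mathfrak L_v^\partial$. It extends to an $R$-linear map
$$\kappa\colon H^{\rm BM}(\mathfrak K)\to\mathfrak L_v .$$

**Proposition 4.2.**

1. *For $v\ne0$, the map $\iota$ is injective on $\hat{\mathfrak g}_v$, and $\hat{\mathfrak g}_v=R\,J_v$. If $n=n(v)\geq0$, then $\mathfrak g_v\cong H^*(S^{[n]})[2n]$ as graded vector spaces.*
2. *For regular $M$ of class $v$, the map $\kappa$ is an isomorphism onto $\iota(\hat{\mathfrak g}_v)$, and $\kappa[M]=\iota(J_v)$.*

*Proof.* *Step 1: points.* View $S$ as the moduli space of the sheaves $\mathcal O_x$, of class $o=(0,0,1)$. For $\gamma=(r,c,s)$, Grothendieck–Riemann–Roch for the diagonal gives $p_1(\gamma)=-c$ and $\int_Sp_2(\gamma)=2(s-r)$.

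Put $\eta=(1,0,0)$ and $\gamma'=(r',c',s')$. The relevant pairings are as follows.

| | $[S]$ | $L_{-2}e^o$ | $L_{-1}(\eta_{-1}e^o)$ |
|---|---|---|---|
| $p_1(\gamma)p_1(\gamma')$ | $cc'$ | $rs'+r's-cc'$ | $rs'+r's$ |
| $p_2(\gamma)$ | $2s-2r$ | $2r$ | $2s$ |

So $\kappa[S]=-L_{-2}e^o=\iota(J_o)$ in $V_o/L_{-1}V_o$.

*Step 2: Hilbert schemes.* View $S^{[n]}$ as the moduli space of the shifted ideal sheaves $I[1]$, of class $v_n=-(1,0,1-n)$. The space $\mathbb P(\mathrm{RHom}(I,\mathcal O_x))$ over $S\times S^{[n]}$ has virtual dimension $2n+2$. Taking the kernel maps it to $S^{[n+1]}$, and this map is étale of degree $n+1$ over the reduced subschemes. By (3.1), (3.2) and Lemma 2.1(3) with $\xi=\Delta(\tau)$,
$$(n+1)\,\kappa[S^{[n+1]}]=\pm\big[\kappa[S],\kappa[S^{[n]}]\big].$$
By induction and Proposition 2.4, $\kappa[S^{[n]}]\in\iota(\mathfrak g_{v_n})$.

The ring $H^*(S^{[n]})$ is generated by tautological classes [Mar02]. So $\kappa$ embeds $H_*(S^{[n]})=R^\partial_{v_n}[S^{[n]}]$ in $\iota(\mathfrak g_{v_n})$. By Göttsche's formula and Theorem 2.3(1), $H_*(S^{[n]})$ and $\mathfrak g_{v_n}$ have the same dimension. Hence $\iota$ is injective on $\mathfrak g_{v_n}$, and the two images coincide. For degree reasons, $\kappa[S^{[n]}]$ is a multiple of $\iota(J_{v_n})$.

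To find the multiple, take $\gamma=(0,H,0)$. Then
$$\int_{S^{[n]}}p_1(\gamma)^{2n}=\frac{(2n)!}{2^nn!}(H^2)^n .$$
On $W_{v_n}$, the operator $p_1(\gamma)=\sum_kx_k\gamma_k$ kills $e^{v_n}$ and acts on oscillators as a derivation, with
$$\beta_{-1}\mapsto-\gamma_{-1},\qquad\gamma_{-1}\mapsto(\gamma,\gamma)x_1,\qquad x_1\mapsto0.\tag{4.1}$$
Since $(\gamma,\gamma)=-H^2$, this gives the same value for $\int p_1(\gamma)^{2n}J_{v_n}$. So the multiple is $1$.

*Step 3: the general case.* By Witt's theorem, any $v\ne0$ with $n(v)=n\geq0$ is the image of $v_n$ under an isometry of $\Lambda_{\mathbb Q}$. So (1) follows from Step 2, Proposition 2.4(3) and (2.1). Part (2) follows in the same way, using Theorem 4.1 for $M_\sigma(v)$ and a twist by a line bundle for sheaves of rank one. ∎

From now on we identify $\hat{\mathfrak g}_v$ with its image in $\mathfrak L_v$ for $v\ne0$.

### 4.2. Hecke correspondences

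Let $k,w\in\Lambda_{\rm alg}$ be linearly independent, and put $f=k+w$. Let $\mathfrak K\subset\mathfrak M_k$ be the stack of a regular moduli space $M$. Let $\mathfrak F\subset\mathfrak M_f$ be either the stack of a regular moduli space or a quasi-compact open stack of sheaves. Let $\mathfrak W\subset\mathfrak M_w$ be open. Assume, for all $K\in\mathfrak K$ and $F\in\mathfrak F$, that

- $\mathrm{Ext}^i(K,F)=0$ for $i\neq0,1$;
- the cone of every nonzero map $K\to F$ lies in $\mathfrak W$.

Let $\mathfrak E$ be the stack of triangles $K\to F\to E$ with $K\in\mathfrak K$, $F\in\mathfrak F$ and nonzero first map. It has projections $q\colon\mathfrak E\to\mathfrak K\times\mathfrak W$ and $\pi\colon\mathfrak E\to\mathfrak F$.

**Proposition 4.3.** *For every $\xi\in R\otimes R$ there is $\eta\in R$ such that*
$$\varepsilon(k,w)\,\pi_*q^!\big(\xi\cap([\mathfrak K]^{\rm red}\boxtimes[\mathfrak W]^{\rm red})\big)=\eta\cap[\mathfrak F]^{\rm red}\qquad\text{and}\qquad\eta J_f=[J_k,J_w]_\xi .$$

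*Proof.* We have $\det F=\det K\otimes\det E$. So the maps $(\det K,\det E)$ and $(\det K,\det F)$ from $\mathfrak E$ to $\mathbf{Pic}^2$ differ by an automorphism of $\mathbf{Pic}^2$. This automorphism preserves the truncation $\mathrm{Pic}^2$. Hence both maps give the same base change $\mathfrak E^{\rm red}$.

The first description shows that
$$[\mathfrak E^{\rm red}]^{\rm vir}=q^!\big([\mathfrak K]^{\rm red}\boxtimes[\mathfrak W]^{\rm red}\big).$$
The second identifies $\mathfrak E^{\rm red}$ with $\mathbb P(\mathrm{RHom}(K,F))$ over $\mathfrak F^{\rm red}\times M$. By our assumptions, this complex has a two-term resolution by vector bundles. If $M$ has only a twisted universal family, we compute on a smooth projective generically finite cover that kills the twist, and divide by the degree.

Both identities are linear for multiplication of $\xi$ by $\Delta(R)$. So by (2.1) we may assume $\partial\xi=0$. Take $(v_1,v_2,v_3)=(-f,k,w)$, the classes of $F[-1]$, $K$ and $E$, and regard $\xi=\xi_{23}$ as an element of $R_{123}^\partial$. On $\mathfrak E$ it equals $\xi_{12}(F[-1],K)$.

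By (3.1) and (3.2), the pushforward of $\xi\cap[\mathfrak E^{\rm red}]^{\rm vir}$ to $\mathfrak F\times M$ is the cap product of $[\mathfrak F]^{\rm red}\boxtimes[M]$ with
$$\Theta=\operatorname{Res}_z\,(e^{z\partial}\otimes1)(\xi_{12})\,\Omega(z),$$
evaluated on $(F[-1],K)$. The operators $\partial\otimes1$ and $-1\otimes\partial$ both act as $d/dz$ under the residue. So $\Theta\in R_{-f}^\partial\otimes R_k^\partial$.

By Proposition 4.2, integration over $M$ pairs the second factor of $\Theta$ with $J_k$. Call the result $\eta'\in R_{-f}^\partial$. Let $\eta\in R_f^\partial$ be obtained from $\varepsilon(k,w)\eta'$ by $p_j(\gamma)\mapsto-p_j(\gamma)$. Then the first identity holds.

By Proposition 2.4(3) for the isometry $-1$, Lemma 2.1(3) and Proposition 2.6,
$$\begin{aligned}\int\eta J_f&=\varepsilon(k,w)\,\langle\Theta,J_{-f}\otimes J_k\rangle\\&=\varepsilon(k,w)\,\varepsilon(-f,k)\int[J_{-f},J_k]_{\xi_{12}}=\int[J_k,J_w]_\xi .\end{aligned}$$
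Replacing $\xi$ by $\Delta(\tau)\xi$ with $\tau\in R_f^\partial$ multiplies $\eta$ by $\tau$. So Lemma 2.1(1) gives the second identity. ∎

## 5. The semistable CoHA – Proof of Theorem 1.1

### 5.1. An upper bound for the Betti numbers

**Proposition 5.1.** *For $\mathcal A$ of type (a), we have $\dim\mathcal H^i_{\mathcal A,v}\leq\dim\mathbf U(\hat{\mathfrak g}_{\mathcal A})_v^i$ for all $i$ and $v$.*

The right side is finite, because only finitely many classes with $n(w)\geq0$ have bounded central charge [Bri08, Lemma 8.2].

*Proof.* *Step 1: generic polarisations.* Let $v_0$ be primitive of positive rank, and let $H$ be generic for $v_0,\dots,mv_0$. By the PBW theorem of [DHS23], the Borel–Moore homology of the semistable stack of class $mv_0$ is the part of degree $m$ of
$$\mathrm{Sym}\Big(\bigoplus_{j\geq1}\mathrm{BPS}_{jv_0}\otimes\mathbb Q[u]\Big).$$
We claim that $\mathrm{BPS}_{jv_0}$ and $\mathfrak g_{jv_0}$ have the same graded dimension for $j\le m$. The main theorem of [DHS23] gives the following.

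- If $n(v_0)<0$, all these spaces vanish.
- If $n(v_0)=0$, only $\mathrm{BPS}_{v_0}=\mathbb Q$ is nonzero.
- If $n(v_0)=1$, each $\mathrm{BPS}_{jv_0}$ is the shifted cohomology of the K3 surface $M_H(v_0)$.
- If $n(v_0)\geq2$, they form the free Lie algebra on the spaces $\mathrm{IH}^*(M_H(jv_0))$.

In the first three cases the claim follows from Proposition 4.2(1).

In the last case we use [PR23]: for generic polarisations, the locally trivial deformation class of $M_H(jv_0)$ depends only on $j$ and $(v_0,v_0)$. Intersection Betti numbers are constant in such deformations. So we may replace $(S,v_0)$ by a K3 surface with Picard group $\mathbb ZH'$ and the vector $(0,H',1)$ of the same square.

By [DHKSV26], the BPS cohomology of class $(0,jH',\chi)$ is independent of $\chi$. For $\chi=1$ it is the shifted cohomology of a smooth moduli space deformation equivalent to $S^{[n(jv_0)]}$. This proves the claim.

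*Step 2: virtual Poincaré series.* Let $I_w$ be the virtual Poincaré series of $\mathfrak M_{\mathcal A,w}$, shifted as in §3.1. Consider the coefficient of $y^v$ in
$$\log\Big(1+\sum_{w\in\Gamma_{\mathcal A}}I_w\,y^w\Big).$$
Toda [Tod08] proves that it is independent of $\sigma$, is invariant under autoequivalences preserving $\mathrm{Stab}^\dagger(S)$, and equals its Gieseker analogue when $v$ is the class of a sheaf.

Shifts, twists by line bundles and the spherical twist in $\mathcal O_S$ move any $v\neq0$ to positive rank. The corresponding coefficient for $\mathrm{Sym}(\hat{\mathfrak g}_{\mathcal A})$ depends only on the square and the divisibility of $v$. So by Step 1, $I_v$ is the Poincaré series of $\mathbf U(\hat{\mathfrak g}_{\mathcal A})_v$, for every $\sigma$.

*Step 3: generic $\sigma$.* Here $\mathfrak M_{\mathcal A,v}$ is a stack of semistable twisted sheaves, or of copies of one spherical object, and its good moduli space is projective [BM14, §7]. Its Borel–Moore homology is therefore pure [Dav24]. So Step 2 computes its Betti numbers.

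*Step 4: arbitrary $\sigma$.* Choose $\sigma'$ near $\sigma$ such that classes with the same $\sigma'$-phase are proportional. Stratify $\mathfrak M_{\mathcal A,v}$ by Harder–Narasimhan type $(v_1,\dots,v_l)$ for $\sigma'$. All the $v_i$ lie in $\Gamma_{\mathcal A}$.

For $i<j$, the factors satisfy $\mathrm{Ext}^2(E_j,E_i)=\mathrm{Hom}(E_i,E_j)^*=0$. So each stratum is an iterated vector bundle stack, of rank $-\sum_{i<j}(v_i,v_j)$, over the product of the $\sigma'$-semistable stacks. By Step 3 and PBW, the shifted Poincaré series of the strata add up to that of $\mathbf U(\hat{\mathfrak g}_{\mathcal A})_v$. The long exact sequences give the inequality. ∎

### 5.2. Proof of Theorem 1.1

Uniqueness is clear, since $\hat{\mathfrak g}_v=R\,J_v$. In case (a), rotate $Z$ so that $\mathcal A=\mathcal P(1)$. In Steps 1–3 we assume that $\operatorname{Im}Z(\Lambda_{\rm alg})=\mathbb Z$.

*Step 1: a module.* Call an object $F$ of the heart $\mathcal P((0,1])$ *minimal* if $\operatorname{Im}Z(F)=1$ and $\mathrm{Hom}(\mathcal A,F)=0$. A nonzero subobject of a minimal object is minimal, with quotient in $\mathcal A$. It follows that:

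- minimal objects are stable, and they are exactly the semistable objects of the heart with $\operatorname{Im}Z=1$;
- a nonzero map between minimal objects is injective, with cokernel in $\mathcal A$.

So the minimal objects of class $f$ form the stack $\mathfrak F_f$ of a regular moduli space, nonempty exactly when $n(f)\ge0$. By Proposition 4.2,
$$\mathbb M:=\bigoplus_{\operatorname{Im}Z(f)=1}H^{\rm BM}(\mathfrak F_f)\ \cong\bigoplus_{\operatorname{Im}Z(f)=1}\hat{\mathfrak g}_f .$$

Let $K,F$ be minimal, with $v(F)-v(K)=w\in\Gamma_{\mathcal A}$. Then $\mathrm{Hom}(F,K)=0$, since no object of $\mathcal A$ has class $-w$. By Serre duality, the hypotheses of §4.2 hold with $\mathfrak W=\mathfrak M_{\mathcal A,w}$. In particular $\pi$ is proper.

The Hall product formula therefore makes $\mathbb M$ a right $\mathcal H_{\mathcal A}$-module. The usual proof of associativity applies because nonzero subobjects of minimal objects are minimal. By Proposition 4.3,
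$$Y*\big(\tau\cap[\mathfrak M_{\mathcal A,w}]^{\rm red}\big)=[Y,\tau J_w]\qquad(Y\in\mathbb M).\tag{5.1}$$

*Step 2: $\mathbf U(\hat{\mathfrak g}_{\mathcal A})$ acts faithfully on $\mathbb M$.* Let $y\neq0$ be a homogeneous polynomial in elements of degrees $v_1,\dots,v_r\in\Gamma_{\mathcal A}$.

Write $Z=(\omega,-)$. The real and imaginary parts of $\omega$ span a negative definite plane. Project $\operatorname{Re}\omega$ orthogonally to the rational hyperplane $\ker\operatorname{Im}Z$. Approximating this vector rationally and scaling, we find $h\in\Lambda_{\rm alg}$ with
$$\operatorname{Im}Z(h)=0,\qquad(h,h)<0,\qquad(h,v_i)<0\ \text{ for all }i.$$

Choose $f_0$ with $\operatorname{Im}Z(f_0)=1$, and put $f=f_0+mh$. For $m\gg0$ we have $n(f)\geq0$, so $\hat{\mathfrak g}_f$ contains $\mathbb Q[u]O_f=\mathbb Q[x]e^f$. By Proposition 2.2, applied to the antipode of $y$, the element $y$ acts nontrivially.

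*Step 3: counting dimensions.* Let $\mathcal H'\subset\mathcal H_{\mathcal A}$ be the subalgebra generated by the classes $\tau\cap[\mathfrak M_{\mathcal A,w}]^{\rm red}$. By (5.1) and Step 2, the action on $\mathbb M$ defines a graded surjection
$$\mathcal H'\to\mathbf U(\hat{\mathfrak g}_{\mathcal A}),\qquad\tau\cap[\mathfrak M_{\mathcal A,w}]^{\rm red}\mapsto\tau J_w .$$
By Proposition 5.1, it is bijective and $\mathcal H'=\mathcal H_{\mathcal A}$. Its inverse is $\Phi$.

*Step 4: arbitrary $\sigma$.* Fix $c>0$. It suffices to prove the theorem in the degrees $v$ with $|Z(v)|\leq c$. Keep $\operatorname{Re}Z$ fixed, and move $\operatorname{Im}Z$ to a nearby rational form that vanishes on $\Lambda_{\rm alg}\cap\ker\operatorname{Im}Z$. Let $\sigma'=(Z',\mathcal P')$ be the resulting stability condition.

As $Z'$ varies near $Z$, the classes with $n(w)\geq0$ and $|Z'(w)|\leq2c$ stay in a finite set. So if the move is small, any such class with charge near the negative real axis lies in $\ker\operatorname{Im}Z$. Its charge is then real for both $Z$ and $Z'$.

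Take an object of mass at most $c$ that is semistable of phase $1$ for one of $\sigma,\sigma'$. Its stable factors for the other have phases near $1$, hence equal to $1$. Thus $\mathcal P(1)$ and $\mathcal P'(1)$ have the same objects of mass at most $c$. Their Lie algebras also agree in this range. After rescaling $\operatorname{Im}Z'$, Steps 1–3 apply to $\sigma'$.

*Step 5: case (b).* Fix $v$, and consider the stability condition attached to $\exp(bH+itH)$, with $b\ll0$ and $t\gg0$ very general. The classes with the same phase as $v$ are those whose Hilbert polynomial is a positive multiple of $P_v$. For those with $P_w\leq P_v$, the semistable objects are the Gieseker semistable sheaves ([Bri08, §14], [Tod08, §6]). So case (b) follows from case (a), degree by degree. ∎

## 6. The CoHA of all coherent sheaves – Proof of Theorem 1.2

In this section $\mathfrak M_v$ stands for $\mathfrak M_{{\rm Coh},v}$.

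### 6.1. Harder–Narasimhan strata

Attach to a type the polygon whose edges are the vectors $(P_{v_i}(m),P_{v_i}(m'))$, for $m\gg m'\gg0$. Order types by their polygons. We use two standard facts.

First, a sheaf with a filtration whose quotients have the classes of a type $\alpha$ has Harder–Narasimhan polygon at least that of $\alpha$. Equality holds only for the Harder–Narasimhan filtration itself.

Second, the sheaves with polygon at most that of $\alpha$ form a quasi-compact open substack. Boundedness holds because the polygon bounds the length of the zero-dimensional part, the degree of the torsion, and the maximal slopes of the pure parts [HL10, §3.3].

Call a finite union $\mathfrak U$ of these open substacks *admissible*. The admissible substacks exhaust $\mathfrak M_v$.

As in §5.1, the stratum of type $\alpha$ is an iterated vector bundle stack over a product of semistable stacks. By Theorem 1.1, its Borel–Moore homology is $\mathbf U_\alpha$ as an $R$-module. This lies in even degrees. So the long exact sequences split into short ones, and $H^{\rm BM}(\mathfrak U)$ has a finite filtration whose quotients are the $\mathbf U_\alpha$ for the strata in $\mathfrak U$.

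### 6.2. A torsion criterion

Fix an admissible $\mathfrak U\subset\mathfrak M_v$ and an integer $N\gg0$. Put
$$\gamma=v(\mathcal O(-N)),\qquad r=(\gamma,v),\qquad\delta=r\,p_2(\gamma)-p_1(\gamma)^2 .$$
A class is *$\delta$-torsion* if it is killed by a power of $\delta$.

**Lemma 6.1.**

1. *A $\delta$-torsion class in $H^{\rm BM}(\mathfrak U)$ is determined by its restriction to the semistable locus. This restriction lies in $\Phi(\hat{\mathfrak g}_v)$.*
2. *The classes $\tau\cap[\mathfrak M_v]^{\rm red}$ are $\delta$-torsion on $\mathfrak U$. So is the commutator of $a=\tau'\cap[\mathfrak M_{v'}]^{\rm red}$ and $b=\tau''\cap[\mathfrak M_{v''}]^{\rm red}$, whenever $v'+v''=v$.*

*Proof.* (1) Refine the filtration of §6.1 by the PBW filtrations. Its quotients are then summands of $R$-modules $\hat{\mathfrak g}_{w_1}\otimes\dots\otimes\hat{\mathfrak g}_{w_l}$. The only one with $l=1$ is $\Phi(\hat{\mathfrak g}_v)$, in the homology of the semistable locus.

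Put $r_i=(\gamma,w_i)$, which is positive for $N\gg0$. On $\hat{\mathfrak g}_{w_i}=\mathfrak g_{w_i}[u_i]$, the class $p_k(\gamma)$ acts as $r_iu_i^k$ plus terms of lower order in $u_i$. So the leading term of $\delta$ is
$$\sum_{i<j}r_ir_j(u_i-u_j)^2.$$
Hence $\delta$ is injective on every quotient with $l\geq2$, and (1) follows.

(2) The spaces $H^0(E(N))$ form a vector bundle of rank $r$ on $\mathfrak U$. In terms of its Chern roots, $\delta=\sum_{i<j}(t_i-t_j)^2$. Its frame bundle $Q$ is a derived scheme with quasi-projective truncation. Let $T\subset\mathrm{GL}_r$ be the diagonal torus. Then $H^{\rm BM}(\mathfrak U)$ embeds in $H^{{\rm BM},T}(Q)$.

By the Nullstellensatz, it suffices to show that our classes vanish after localising at each non-scalar point $t\in\operatorname{Lie}T$. Let $T'\subset T$ be the smallest subtorus whose Lie algebra contains $t$. We use virtual localisation ([GP99], [AKLPR]): for a quasi-smooth $T$-scheme $X$, localised at $t$, the class $[X]^{\rm vir}$ is the pushforward of $[X^{T'}]^{\rm vir}/e(N^{\rm vir})$.

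A $T'$-fixed point of $Q$ is a framed sheaf $E=\bigoplus E_j$, graded by the distinct eigenvalues of $t$. There are at least two summands, and all are nonzero.

Take first $X=Q^{\rm red}$. Only the product of the $\det E_j$ is constrained to lie in $\mathrm{Pic}$. By §3.3, the map $\det E_1\colon X^{T'}/T\to\mathbf{Pic}$ is still quasi-smooth. Since $[\mathbf{Pic}]^{\rm vir}=0$, we get $[X^{T'}]^{\rm vir}=0$. This proves the first assertion.

For $a*b$, take $X=\mathfrak E^{\rm red}\times_{\mathfrak M_v}Q$, where $\mathfrak E^{\rm red}$ is the stack of sequences $0\to E'\to E\to E''\to0$ over $\mathfrak M^{\rm red}_{v'}\times\mathfrak M^{\rm red}_{v''}$. The fixed locus parametrises graded sequences. It is quasi-smooth over the product of the reduced stacks of graded sheaves $E'$ and $E''$. By the preceding argument, a component contributes zero unless $E'$ and $E''$ each have a single weight.

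On the remaining components, $E=E'\oplus E''$ with two distinct weights. The same components occur for $b*a$, with the same derived structure, the same map to $Q$ and the same tautological integrand. The two virtual normal bundles differ only in that one contains $-\mathrm{RHom}(E'',E')$ where the other contains $-\mathrm{RHom}(E',E'')$. By Serre duality, their Euler classes differ by the sign
$$(-1)^{(v',v'')}=\varepsilon(v',v'')\,\varepsilon(v'',v').$$
So the contributions to $a*b-b*a$ cancel. ∎

By Lemma 6.1 and Theorem 1.1, formula (1.1) gives a well-defined injective $R$-linear map $\Phi\colon\hat{\mathfrak g}_{\rm Coh}\to\mathcal H_{\rm Coh}$, whose image is closed under commutators. Define a second Lie bracket on $\hat{\mathfrak g}_{\rm Coh}$ by
$$\Phi\{X,Y\}=\Phi X*\Phi Y-\Phi Y*\Phi X .$$
It can be computed by restricting to the semistable locus.

### 6.3. Identification of the bracket

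**Proposition 6.2.** *We have $\{X,Y\}=[X,Y]$ for all $X\in\hat{\mathfrak g}_v$ and $Y\in\hat{\mathfrak g}_w$ with $v,w\in\Gamma_{\rm Coh}$.*

*Proof.* *Step 1: $v$ has rank one and smaller reduced Hilbert polynomial than $w$.* This includes all $w$ of rank zero. Let $\mathfrak F$ be the semistable locus of class $v+w$.

A sheaf $F\in\mathfrak F$ has no quotient of class $v$, so $\Phi Y*\Phi X$ vanishes on $\mathfrak F$. Its subsheaves of class $v$ are torsion-free of rank one. For any torsion-free $K$ of class $v$, every nonzero map $K\to F$ is injective, and $\mathrm{Hom}(F,K)=0$. So Proposition 4.3, with $\mathfrak W=\mathfrak M_w$, shows that $\Phi X*\Phi Y$ and $\Phi[X,Y]$ agree on $\mathfrak F$.

Below, $s=v(\mathcal O(-N))$, with $N$ large compared with $v$ and $w$. Note that $J_s=e^s$.

*Step 2: $v$ and $w$ have rank zero.* Put $t=v+w$. By Step 1 and the two Jacobi identities, $\{X,Y\}-[X,Y]$ commutes with $\hat{\mathfrak g}_k$ for every $k\in\Lambda_{\rm alg}$ of rank one. The elements of $\hat{\mathfrak g}_t$ with this property form an $(R_t,\partial)$-submodule. By Lemma 2.1(2), it suffices to show that $e^t$ does not lie in it. We may assume $n(t)\geq0$.

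Put $j=(t,s)-1\geq0$. Choose $\gamma$ with $(\gamma,t)=(\gamma,s)=1$. The formula for $Y(e^t,z)e^{-s}$ gives
$$\int p_1(\gamma)^j\,[e^t,e^{-s}]=\pm1 .$$
So $[e^t,e^{-s}]\ne0$. By Theorem 2.3(2), $e^t$ acts nontrivially on $\mathfrak g_{s-t}$, and $s-t$ has rank one.

*Step 3: generators.* The elements $e^{s},e^{-s}$ generate a copy of $\mathfrak{sl}_2$. For $v$ of positive rank, it acts on $\bigoplus_j\hat{\mathfrak g}_{v+js}$ with finitely many weights. The weight of $\hat{\mathfrak g}_v$ is $(s,v)>0$. Hence
$$\hat{\mathfrak g}_v=[e^s,\hat{\mathfrak g}_{v-s}].\tag{6.1}$$
The class $v-s$ lies in $\Gamma_{\rm Coh}$, and Step 1 applies to this bracket.

*Step 4: $v$ has rank zero.* We induct on the rank of $w$. Ranks zero and one are covered by Steps 2 and 1. In rank at least two, write $Y=[e^s,Y']=\{e^s,Y'\}$. Then
$$\{X,Y\}=\{\{X,e^s\},Y'\}+\{e^s,\{X,Y'\}\}.$$
The bracket $\{X,Y'\}$ is known by induction. The other three fall under Step 1, because the slopes of $s$ and $s+v$ tend to $-\infty$ as $N$ grows, while those of $w-s$ and $v+w-s$ tend to $+\infty$. So $\{X,Y\}=[X,Y]$.

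*Step 5: the general case.* We induct on the rank of $v$. Write $X=[e^s,X']=\{e^s,X'\}$. Then
$$\{X,Y\}=\{e^s,\{X',Y\}\}-\{X',\{e^s,Y\}\}.$$
Every bracket on the right is known, by Step 1 or by induction. ∎

### 6.4. Proof of Theorem 1.2 and Corollary 1.3

By Proposition 6.2, $\Phi$ extends to an algebra homomorphism $\mathbf U(\hat{\mathfrak g}_{\rm Coh})\to\mathcal H_{\rm Coh}$.

For fixed $\rho$, restriction to the semistable loci is an algebra homomorphism $\bigoplus_{v\in\Gamma_{\mathrm{Coh}^\rho}}\mathcal H_{{\rm Coh},v}\to\mathcal H_{\mathrm{Coh}^\rho}$. Indeed, subsheaves and quotients of a semistable sheaf with the same reduced Hilbert polynomial are semistable. Its composite with $\Phi$ is the isomorphism of Theorem 1.1.

Let $\alpha=(v_1,\dots,v_l)$ be a type. Classes in $\Phi(\mathbf U_\alpha)$ are supported on the sheaves that have a filtration with quotients of classes $v_1,\dots,v_l$. By §6.1, these sheaves lie in the stratum $\alpha$ or in strata with strictly larger polygon. Over the stratum $\alpha$, the stack of such filtrations is the stratum itself. There the Hall product is, up to sign, the identification of $\mathbf U_\alpha$ with the homology of the stratum.

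Let $\mathfrak U$ be admissible. It follows that $\Phi(\mathbf U_\alpha)$ restricts to zero on $\mathfrak U$ unless $\mathfrak U$ contains the stratum $\alpha$. By triangularity, the sum of the remaining $\mathbf U_\alpha$ maps isomorphically onto $H^{\rm BM}(\mathfrak U)$. Passing to the limit over $\mathfrak U$ proves Theorem 1.2.

Corollary 1.3(1) follows from the two theorems and Proposition 4.2(1). Part (2) follows from (6.1) by induction on the rank. ∎

## 7. Comparison with the BPS algebra

*Proof of Corollary 1.4.* Fix $v$. By [Dav24] and [DHS23], the shifted direct image of the dualising complex of $\mathfrak M_{\mathcal A,v}$ on the projective scheme $M_H(v)$ has the form $\bigoplus_{j\geq0}\mathcal P_j[-j]$, with each $\mathcal P_j$ a pure perverse sheaf. The degree $v$ part of the BPS algebra is $H^*(\mathcal P_0)$.

Comparing Theorem 1.1 with the PBW theorem of [DHS23] shows that $\mathfrak g_{\mathcal A}$ has the graded dimension of the BPS Lie algebra. So $\mathbf U(\mathfrak g_{\mathcal A})_v$ and $H^*(\mathcal P_0)$ have the same dimension, and it suffices to prove one inclusion.

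Put
$$h=P_v(m')\,v(\mathcal O(-m))-P_v(m)\,v(\mathcal O(-m')),\qquad m\gg m'\gg0.$$
The class $\ell=p_1(h)$ is the pullback of an ample class on $M_H(v)$, namely the polarisation given by its GIT construction [HL10, §4.3]. By hard Lefschetz, $H^*(\mathcal P_j[-j])$ is a sum of $\ell$-strings centred in degree $j$.

On the other hand, $h$ is orthogonal to $\Gamma_{\mathcal A}$, and
$$(h,h)=2\big(P_v(m)-P_v(m')\big)^2-P_v(m)P_v(m')(m-m')^2H^2<0 .$$
So the orthogonal Lie algebra of the three bosons $h(z)$, $\beta(z)$, $x'(z)$ is a copy of $\mathfrak{sl}_2$ acting on each $\mathfrak g_w$ with $w\in\Gamma_{\mathcal A}$. Its Cartan element is the cohomological degree. By (4.1) with $\gamma=h$, its raising operator is $\ell$. Hence $\mathbf U(\mathfrak g_{\mathcal A})_v$ is a sum of $\ell$-strings centred in degree $0$.

There is no nonzero degree-preserving $\mathbb Q[\ell]$-linear map from a string centred in degree $0$ to one centred in degree $j>0$. Therefore $\Phi(\mathbf U(\mathfrak g_{\mathcal A})_v)\subset H^*(\mathcal P_0)$, as required.

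Finally, consider the augmentation ideal of the BPS algebra modulo its square. By the presentation in [DHS23], its part of degree $v$ is $\mathrm{IH}^*(M_H(v))$ when $v$ is a primitive positive root. For $\mathbf U(\mathfrak g_{\mathcal A})$, the same quotient is $\mathfrak g_{\mathcal A}/[\mathfrak g_{\mathcal A},\mathfrak g_{\mathcal A}]$. ∎
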